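\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[prop]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathbb B}
\newcommand{\KK}{\mathbb K}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cZ}{\mathcal Z}
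\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\vv}{\mathfrak v}
\newcommand{\ww}{\mathfrak w}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}

\title{On Dade's projective conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Dade's projective conjecture for all blocks of all finite groups, together with its numerical refinement by Galois automorphisms. We deduce the Alperin--McKay--Navarro conjecture. The proof counts branched covers of the Fargues--Fontaine curve and does not use the classification of finite simple groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite group $G$ and a normal $p$-subgroup $Q$ of $G$. Characters take values in $\overline{\QQ}$, which we embed into $\overline{\QQ}_p$. For $\chi\in\Irr(G)$ put $h_\chi=|G|/\chi(1)$. The \emph{defect} $d(\chi)$ is the exponent of $p$ in $h_\chi$.

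A \emph{chain} of length $|\sigma|=k$ is a sequence $\sigma=(Q=P_0<\dots<P_k)$ of $p$-subgroups of $G$, each of them normal in $P_k$. We write $G_\sigma$ for its stabiliser. Every $p$-block of $G_\sigma$ induces to a block of $G$ by \cite{KR}. Given a block $B$ of $G$, an integer $d$ and a linear character $\lambda$ of $Q$, let $\cC(B,d,\lambda)$ be the set of $G$-orbits of pairs $(\sigma,\psi)$, where $\psi\in\Irr(G_\sigma)$ has defect $d$, lies over a $G$-conjugate of $\lambda$, and belongs to a block inducing to $B$.

\begin{thm}\label{intro_A}
Assume that $Q=O_p(G)$ is central and is not a defect group of $B$. Then for all $d$ and $\lambda$
$$\sum_{(\sigma,\psi)\in\cC(B,d,\lambda)}(-1)^{|\sigma|}=0.$$
\end{thm}

This is the projective conjecture of Dade \cite{Dade2}, in the form used in \cite[Chapter 9]{NavBook}. The case $Q=1$ is his ordinary conjecture \cite{Dade1}. By a theorem of Eaton \cite{Eaton}, Theorem \ref{intro_A} implies the ordinary weight conjecture of Robinson \cite{RobW} for all blocks.

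We prove a stronger statement. Let $\mathcal H=\Gal(\Qp(\mu_{|G|})/\Qp)$. This is the group of those automorphisms of $\QQ(\mu_{|G|})$ which raise all roots of unity of order prime to $p$ to one and the same power of $p$.

\begin{thm}\label{intro_B}
Let $Q$ be any normal $p$-subgroup of $G$, and let $\tau\in\Aut(G)\times\mathcal H$ stabilise $Q$, $B$ and $\lambda$. If $p^d>|Q|$ then
$$\sum_{(\sigma,\psi)\in\cC(B,d,\lambda)^\tau}(-1)^{|\sigma|}=0.$$
\end{thm}

For characters of height zero this yields the blockwise conjecture of Navarro \cite[Conjecture B]{Nav}, known as the Alperin--McKay--Navarro conjecture.

\begin{thm}\label{intro_C}
Let $D$ be a defect group of $B$ and let $b$ be the Brauer correspondent of $B$ in $N_G(D)$. Then every $\tau\in\mathcal H$ fixes as many characters of height zero in $B$ as in $b$.
\end{thm}

\begin{remar}
Theorem \ref{intro_A} was proved for $p$-solvable groups by Robinson \cite{RobS} and was reduced to a condition on simple groups by Sp\"ath \cite{Spath}. Galois refinements of it were proposed by Uno \cite{Uno} and proved for $p$-solvable groups by Turull \cite{Turull}. Using the classification, Cabanes and Sp\"ath \cite{CS} proved the McKay conjecture, and Ruhstorfer \cite{Ruh} proved Theorem \ref{intro_C} for $p=2$ and $\tau=1$. Chen \cite{Chen} recently gave a reduction theorem for the Alperin--McKay--Navarro conjecture. The blockwise Alperin weight conjecture, which by \cite{KR} amounts to the case $Q=1$ of Theorem \ref{intro_A} summed over $d$, is proved in \cite{OAI}. We use none of these results.
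\end{remar}

\begin{remar}
Theorems \ref{intro_B} and \ref{intro_C} count the fixed points of one automorphism at a time. We do not obtain bijections equivariant for non-cyclic groups, and we say nothing about Schur indices or about character degrees modulo $p$.
\end{remar}

\subsection{A character formula}
Let us start with a closed oriented surface of genus $g$ with $n$ marked points, and with central elements $c_i=\sum_{x\in G}c_i(x)x$ of the group algebra. Count the $G$-torsors $\rho$ on the punctured surface with weight $|\Aut\rho|^{-1}\prod_i c_i(g_i)$, where $g_i$ is the monodromy around the $i$-th point. By the formula of Frobenius the result is
\begin{equation}\label{frobenius}
\sum_{\chi\in\Irr(G)}h_\chi^{2g-2}\,\omega_\chi(c_1)\cdots\omega_\chi(c_n),
\end{equation}
where $\omega_\chi$ is the central character of $\chi$. To see defects we need a surface for which $h_\chi$ is replaced by its $p$-part. Let $F$ be a finite extension of $\Qp$ with absolute Galois group $\Gamma_F$. Let $\cN_F(c_1,\dots,c_n)$ be the same count on the Fargues--Fontaine curve of $F$.

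\begin{thm}\label{intro_D}
This count is finite. If $F$ contains the roots of unity of order $(2|G|)!$ then
$$\cN_F(c_1,\dots,c_n)=\sum_{\chi\in\Irr(G)}p^{[F:\Qp]d(\chi)}\,\omega_\chi(c_1)\cdots\omega_\chi(c_n).$$
\end{thm}

For $n=0$ the left-hand side is $|\Hom(\Gamma_F,G)|/|G|$. If in addition $G$ is a $p$-group, the formula is due to Yamagishi \cite{Yam}.

Letting the branch points collide gives a formula of this shape with unknown coefficients $z_\chi(F)$, and the structure of $\Gamma_F$ shows that they are powers of $p$. We determine the exponents by treating all primes at once. Following the geometric class field theory of Fargues \cite{Far}, we express an $\ell$-adic logarithm of $z_\chi(F)$ through the value of a character at a root of unity. These characters turn out to be the local components of a global one. Artin reciprocity then gives a product formula, which fixes the exponents.

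\subsection{Separating the blocks}
An unramified cover is either tame or has a non-trivial normal $p$-subgroup in its monodromy group, namely the image of wild inertia. Covers of the second kind cancel in an alternating sum over chains. However, this argument does not see blocks. To select a block we have to insert its idempotent at a branch point, and a branched cover can have simple monodromy group.

We therefore insert the idempotent at $n=p^a$ generic points and let $a$ tend to infinity. We show that the covers which behave badly near some branch point occur in numbers divisible by a large power of $p$. The main tool is a Harnack inequality for the radius on which a cover splits. For the remaining covers a maximum principle produces a normal $p$-subgroup, unless the cover is tame on a large annulus. The contribution of these last covers does not change when the residue field of $F$ grows, so they cannot affect the terms of positive defect.

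To our knowledge, the idea of attacking a counting conjecture through the $p$-divisibility of the number of covers with many branch points originates in \cite{OAI}. The cancellation over chains goes back to \cite{KR}.

\subsection{Overview by section}
Section \ref{sec_berk} contains three lemmas on ordinary non-archimedean curves. In Section \ref{sec_discs} we compare small discs on the Fargues--Fontaine curve with ordinary discs. In Section \ref{sec_hur} we show that branched covers form a locally constant family and describe them near a collision of branch points. Theorem \ref{intro_D} is proved in Section \ref{sec_char}. Section \ref{sec_many} treats covers with many branch points, and is independent of Section \ref{sec_char}. In Section \ref{sec_blocks} we prove Theorems \ref{intro_A}, \ref{intro_B} and \ref{intro_C}.

\subsection{Notation}
The letter $C$ denotes a complete algebraically closed non-archimedean field with additive valuation $v$. Geometric points, and discs around them, may be defined over extensions of $C$.

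A \emph{cover} is a finite \'etale morphism. It \emph{splits} if it is a disjoint union of copies of the base. It is \emph{Kummer} in a unit $t$ if it is a disjoint union of covers obtained by adjoining a root of $t$. Let $Z$ be a torsor under a finite group, let $U$ be a connected part of its base and let $z$ be a geometric point above $U$. The \emph{monodromy group at $z$ over $U$} is the stabiliser of the connected component of $Z|_U$ containing $z$. In characteristic $p$ we do not distinguish a space from its perfection, since the two have the same covers.

\section{Covers of Berkovich curves}\label{sec_berk}

In this section $C$ has characteristic $p$, except in Lemma \ref{annulus}(2). Let $\BB$ be the closed unit disc with coordinate $s$.

We use the following properties of continuous subharmonic functions \cite{BR, Thu}. They satisfy the strong maximum principle. They are stable under sums, maxima and summation over the fibres of a torsor. On the affine line they are convex along the skeleton of an annulus, and convex and non-increasing along a path entering an open disc. The sum of their outward slopes at an interior point is non-negative.

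The first lemma is a form of Dwork's transfer principle.

\begin{lem}\label{subharm}
Let $S$ be a smooth curve over $C$, let $\cZ$ be a torsor on $S\times\BB$ under a finite group $H$, and let $Z$ be its restriction to $s=0$. For $z\in Z$ let $H_z(u)$ be the monodromy group at $z$ over the disc $v(s)\ge u$. Then for every subgroup $K$ of $H$ the function
$$\delta_K(z)=\inf\{u\ge0: H_z(u)\subseteq K\}$$
is continuous and subharmonic on $Z$. If $S$ is affinoid, then its maximum on a connected component of $Z$ is attained on the Shilov boundary.
\end{lem}

\begin{proof}
We may assume that $S$ is affinoid. The cover $W=Z\times_S(\cZ/K)$ of $Z\times\BB$ has a tautological section along $s=0$. We have $H_z(u)\subseteq K$ if and only if this section extends over the disc $v(s)\ge u$ above $z$. Expand $f\in\OO(W)$ along the section as $\sum f_is^i$ with $f_i\in\OO(Z)$. The section extends over $v(s)>u$ if and only if $v(f_i(z))+iu\ge0$ for all $i$ and all power-bounded $f$. Hence $\delta_K$ is the supremum of the continuous subharmonic functions $\max(0,-v(f_i)/i)$ with $i\ge1$. It is also finite and upper semicontinuous, because a section over a point or over a closed disc spreads to a neighbourhood. All the assertions follow.
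\end{proof}

For a cover of part of the $t$-line let $\dd\ge0$ be the valuation of the different function of \cite{CTT}. At a point $z$ above the Gauss point of a disc $v(t-b)\ge u$ we have $\dd(z)=v(dt/df)-u$ for a suitable $f$ with $v(f(z))=0$, by \cite[Corollary 2.4.6]{CTT}. Cauchy's inequality therefore gives
\begin{equation}\label{cauchy}
\dd(z)\le c\quad\text{if the cover splits on the disc } v(t-t(z))\ge u+c .
\end{equation}
Part (2) of the next lemma is due to L\"utkebohmert \cite{Lut}.

\begin{lem}\label{annulus}
Let $Z$ be an $H$-torsor on an open annulus with coordinate $t$.
\begin{enumerate}
\item If $C$ has characteristic $p$ and $Z$ splits on every disc $v(t/t_0-1)\ge c$, then $Z$ is Kummer, with components of degree prime to $p$, after removing length $|H|c$ from each end.
\item If $C$ is an extension of $\Qp$, then $Z$ is Kummer after removing from each end a length which depends only on $|H|$ and $v(p)$.
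\end{enumerate}
\end{lem}

\begin{proof}
Above the skeleton we have $\dd\le c$ in case (1), by \eqref{cauchy}. In case (2) the same holds with $c=v(|H|)$, by the usual bound for the different. Let $V$ be the preimage of an open subannulus. By the genus formula for wide open domains \cite[\S4.5]{CTT}, the outward slopes of $\dd$ at the ends of $V$ are integers, and their sum is $-\chi(V)$. Every component of $V$ has at least two ends. So $-\chi(V)\ge0$, with equality only if $V$ is a disjoint union of annuli. Thus $|H|\dd$ is a convex function on the skeleton of the base, with integer slopes and values in $[0,|H|c]$. It is constant at distance more than $|H|c$ from the ends.

Over this region each component is an annulus on which $t=w^e(1+g)$, where $g$ is a topologically nilpotent Laurent series in $w$ without constant term. We have $\dd=v(e+wg'/(1+g))$. In case (1) this is constant only if $p\nmid e$, and then $1+g$ is an $e$-th power. In case (2), $1+g$ becomes an $e$-th power after removing a further bounded length.
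\end{proof}

Now let $C$ be the metric ultraproduct of a family of fields $C_j$. Put $y=c_0t+\sum_kc_k/(t-b_k)$, where the finitely many closed discs $|t-b_k|\le|c_k|$ are disjoint and lie in $|c_0t|<1$. Lifting the coefficients of $y$ gives affinoids $U_j=\{|y|\le1\}$ over $C_j$ for almost all $j$. Let $U$ be the connected open set $\{|y|<1\}$ over $C$.

\begin{lem}\label{montel}
Let $Z_j\to U_j$ be covers of degree $d$ which split on all discs of some fixed radius. Then there is a cover $Z$ of $U$ whose restriction to every affinoid in $U$ spreads out to the $Z_j$. Every family of morphisms between two such families comes from a unique morphism of the limits.
\end{lem}

\begin{proof}
The ring $\OO(Z_j)^\circ$ is finite over $\OO_{C_j}\langle y\rangle$ by \cite[\S6.4]{BGR}. It is free, since its reduction is torsion free. Its discriminant is the $d$-th power of the discriminant of $\OO(U_j)^\circ$ times a unit of $C_j\langle y\rangle$. By \eqref{cauchy} this unit has bounded valuation.

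Choose bases. The structure constants and the matrices of generators of $\OO(U_j)$ are uniformly bounded power series in $y$. So they converge uniformly on smaller discs, and their coefficientwise limits define a torsion free algebra of rank $d$ over $U$. The norm of its relative discriminant is the limit of the above units, which is a unit. Hence the algebra is \'etale. Morphisms are given by power-bounded matrices and pass to the limit in the same way.
\end{proof}

\section{Discs on the Fargues--Fontaine curve}\label{sec_discs}

Let $F$ be a finite extension of $\Qp$ with uniformiser $\pi$ and residue field $\mathbb F_q$. All perfectoid spaces are over $\overline{\mathbb F}_q$. Let $X=\Spd\breve F/\varphi^{\ZZ}$ be the diamond of degree one divisors. Then $X_S=X\times S$ has the same \'etale site as the relative Fargues--Fontaine curve over $S$, on which every $x\in X(S)$ defines a Cartier divisor \cite{Far}. We usually write $X$ for $X_{\Spa C}$, and $X\otimes E$ for the cover attached to an \'etale $F$-algebra $E$. We use the following facts.
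\begin{itemize}
\item[(F1)] The fundamental group of $X_{\Spa C}$ is $\Gamma_F$, and divisors of degree zero on the curve are principal \cite{FF}.
\item[(F2)] The sections of $\OO(1)$ cutting out a given divisor form an $F^\times$-torsor over $X$. Its total space is the punctured open unit disc, with the Lubin--Tate action of $\OO_F^\times$ and with $\pi$ acting by $t\mapsto t^q$. Its monodromy $\Gamma_F\to\widehat{F^\times}$ is inverse to the suitably normalised Artin map \cite{Far}.
\item[(F3)] Covers satisfy v-descent. In a quasi-compact quasi-separated family, covers of a geometric fibre and their morphisms spread to an \'etale neighbourhood, uniquely after shrinking \cite[\S\S9--11]{Sch}. In particular, if a family has connected fibres and v-local sections, then a cover which splits on every fibre comes from the base.
\end{itemize}

Locally, a point $x\in X(R,R^+)$ is given by a primitive element $\xi_x\in W_{\OO_F}(R^+)$ of degree one. For geometric points $x,y$ of $\Spd\breve F$ put
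$$\nu(x,y)=v(\xi_x(y))/v(\pi)-1,$$
computed in the untilt at $y$. Where $\nu$ is positive it is symmetric and ultrametric, as one sees by reducing modulo $(\xi_x,\xi_y)$. For rational $u>0$ let $D(x,u)$ be the \emph{disc} $\{y:\nu(x,y)\ge u\}$. It embeds into $X$.

We also use the \emph{chart} $\kappa\colon t\mapsto\pi-[t]$, a v-cover of $X$ by the punctured open unit disc. We have $[1+a]-1\in[a]+\sum_{k\ge1}\pi^k[a^{1/q^k}]W_{\OO_F}(R^+)$. Hence, if $v(t'/t-1)=u\,v(t)>0$, then
\begin{equation}\label{chart}
\nu(\kappa t,\kappa t')=u\ \text{ for }u\le1,\qquad \nu(\kappa t,\kappa t')\ge\min_{k\ge0}(k+u/q^k)\ \text{ in general}.
\end{equation}

\begin{lem}\label{param}
The map $\beta\colon s\mapsto\xi_x-[s]$ from the disc $v(s)\ge(1+u)v(\pi)$ to $D(x,u)$ is surjective, and it pulls back connected covers to connected covers.
\end{lem}

\begin{proof}
The source is obtained from $D(x,u)$ by adjoining all $p$-power roots of $\xi_x$. Each step is finite flat and has a single point above $x$. So it stays connected after base change to any connected cover.
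\end{proof}

It follows that the supremum norm on $D(x,u)$ is multiplicative. We call it the \emph{Gauss point}. Units have constant valuation. Dividing by $\xi_x$ gives the Schwarz lemma: a power-bounded function vanishing at $x$ has valuation at least $(u'-u)v(\pi)$ on $D(x,u')$.

\begin{lem}\label{uniform}
Let $Z$ be an $H$-torsor on $D(x,u)$.
\begin{enumerate}
\item If $y$ is a geometric point above the Gauss point and $u'>u$, then the monodromy groups over $D(y,u')$ are $p$-groups.
\item $Z$ splits on $D(x,u+L)$, where $L$ depends only on $F$ and $|H|$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalise $v(\pi)=1$. Let $\mathcal K$ be the completed residue field at the Gauss point. By the Schwarz lemma $\mathcal K$ maps to $\OO(D(y,u'))$, and elements of $\mathcal K^\circ$ are congruent to Teichm\"uller constants modulo topologically nilpotent elements. So unramified extensions of $\mathcal K$ split on $D(y,u')$. The value group of $\mathcal K$ is divisible, so its inertia group is pro-$p$. This proves (1).

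What remains of the extension defined by $Z$ is a tower of at most $|H|$ Kummer extensions of degree $p$. A unit on $D(y,u')$ is a Teichm\"uller constant times a unit with value $1$ at $y$. By the Schwarz lemma it is a $p$-th power on $D(y,u'+3v(p))$. Hence $Z$ splits on $D(y,u+L_0)$ with $L_0$ bounded.

Now apply Lemma \ref{subharm} with $K=1$ to the pullback of $Z$ along $(b,s)\mapsto\beta(b+s)$. When $b$ is the Gauss point, the estimate behind \eqref{chart} shows that the disc $v(s/b)\ge L_1$ maps into $D(\beta(b),u+L_0)$, for some bounded $L_1$. So $\delta_K\le L_1$ at $b=0$ as well, and (2) follows from Lemma \ref{param}.
\end{proof}

The same proof gives (2) for ordinary discs in characteristic zero, where it is a theorem of Dwork and Robba \cite{DR}.

\begin{lem}\label{compare}
Let $x\in X(S)$ be given by $\xi$, let $1\le N\le u$ be integers and put $w=\xi/\pi^{u+1}$. Let $\BB^\sharp$ be the ordinary unit disc over the untilt of $S$ at $x$. Then $w$ identifies the quotient of $D(x,u)$ by the relation $\nu\ge u+N$ with the quotient of $\BB^\sharp$ by congruence modulo $\pi^N$. On corresponding saturated open subsets, the categories of covers which split on every equivalence class are equivalent.
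\end{lem}

\begin{proof}
The points of $D(x,u)$ are given by the elements $\xi-\pi^{u+1}a$ with $a\in W_{\OO_F}(R^+)$. Their integral untilts all agree modulo $\pi^{u+1}$. Two of these points satisfy $\nu\ge u+N$ if and only if the elements $a$ are congruent modulo $(\xi,\pi^N)$. This proves the first assertion. Both quotient maps are families of discs, so by (F3) both categories consist of the covers of the common quotient.
\end{proof}

When $N$ is large, this equivalence matches the covers $w^{1/m}$ of corresponding annuli. By Lemma \ref{uniform}(2), a cover of bounded degree splits on every class which keeps a bounded distance from its branch points.

\begin{cor}\label{kummer}
For every $d$ there is an $L$ with the following property. If $L\le u_1<u_2\le\infty$, then every cover of degree at most $d$ of $\{u_1\le\nu(x,\cdot)<u_2\}$ is Kummer in $\xi_x$ on $\{u_1+L\le\nu(x,\cdot)<u_2-L\}$.
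\end{cor}

\begin{proof}
Apply Lemmas \ref{compare} and \ref{annulus}(2) to overlapping annuli of a fixed large length. The resulting isomorphisms with Kummer covers can be glued, because restriction of Kummer covers to a subannulus is fully faithful.
\end{proof}

In particular, a torsor on the complement of finitely many points of $X$ has a local monodromy $\widehat\ZZ(1)\to H$ at each of them, defined up to conjugacy. We call its images the \emph{inertia groups}.

\section{Hurwitz spaces}\label{sec_hur}

\begin{prop}\label{loc_const}
Let $x_1,\dots,x_n\in X(S)$ be everywhere distinct. The covers of degree at most $d$ of $X_T\setminus\bigcup x_i$, for $T$ over $S$, form a locally constant stack on $S$. Its fibres have finitely many isomorphism classes and finite sets of morphisms.
\end{prop}

\begin{proof}
By Corollary \ref{kummer} and (F3), such a cover is, locally on the base, Kummer on punctured discs of a fixed radius. So it is determined by its restriction to a fixed quasi-compact subset. Hence covers of a geometric fibre, and their morphisms, spread to a neighbourhood.

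\emph{Step 1: morphisms are locally constant.} It is enough to show that the set of connected components of the fibres of a cover $Z$ is locally constant. Using the Kummer description we extend $Z$ to a vector bundle of algebras $\mathcal E$ on the relative Fargues--Fontaine curve. At a geometric point $s$ the algebra $\mathcal E_s$ is reduced, so it has no positive slopes. Thus $H^0(\mathcal E_s)$ is an \'etale $F$-algebra whose dimension is the multiplicity of the slope zero. This dimension is upper semicontinuous, because the Harder--Narasimhan polygon is \cite[Theorem 7.4.5]{KL}. On the other hand, after a finite extension of $F$ the algebra $H^0(\mathcal E_s)$ is spanned by idempotents, and these spread. So $H^0(\mathcal E_s)$ is locally constant.

\emph{Step 2: if the $x_i$ are defined over $C$, then every cover over $C'\supseteq C$ descends to $C$.} Trivialise the cover at a $C$-point. The space $\Spa C'\times_{\Spa C}\Spa C'$ is connected. The two pullbacks of the cover to it agree on the diagonal. By Step 1 there is a unique isomorphism between them which respects the trivialisations, and this is a descent datum.

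\emph{Step 3.} We may assume that $S$ is strictly totally disconnected. Let $s\in S$. We must show that finitely many covers at $s$ account for all covers at all points near $s$. Suppose not. Then there are points $s_j$ approaching the component of $s$ along an ultrafilter, and covers $Z_j$ at $s_j$, such that no cover at $s$ spreads to $Z_j$ for almost all $j$. The ultraproduct $C$ of the residue fields of the $s_j$ is an extension of the residue field of $s$.

By (F2) we may view $Z_j$ as an $F^\times$-equivariant cover of the punctured open disc with $n$ orbits removed. Let $\Omega$ be the corresponding domain over $C$. The removed set meets each closed annulus in a compact set of classical points, so $\Omega$ is exhausted by sets $U$ as in Lemma \ref{montel}. The map to $X$ is uniformly continuous. So by Lemma \ref{uniform} all discs of some fixed radius in $U_j$ map into discs of $X$ on which $Z_j$ splits.

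Lemma \ref{montel} now gives an $F^\times$-equivariant cover $Z$ of $\Omega$. The action is continuous: on each $U$ a fixed open subgroup moves points within these small discs, and it acts on every $Z_j$ through the splitting. Hence $Z$ is a cover of $X_{\Spa C}\setminus\bigcup x_i$. By Step 2 it comes from $s$, and by construction it spreads to almost all $Z_j$. This is a contradiction.
\end{proof}

Torsors under an \'etale $F$-group scheme, on $X$ or on a cover of $X$, are diagrams of covers. So the proposition applies to them too.

\begin{defi}
A \emph{cluster} of level $u$ with centre $\xi$ is a tuple of points $x_j=(\xi-\pi^{u+1}\tilde a_j)$. Its \emph{shape} is the tuple of the images $a_j$ of the $\tilde a_j$ in the untilt at $\xi$. We always fix a bound for $v(a_i-a_j)/v(\pi)$ and then take $u$ large.
\end{defi}

\begin{prop}\label{glue}
Let $(x_j)$ be a cluster with centre $x$, and let $\Sigma$ be a finite set of points outside a fixed disc around $x$. For covers of bounded degree and sufficiently large level there is an equivalence
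$$\Cov\big(X\setminus(\Sigma\cup\{x_j\})\big)\simeq\Cov\big(X\setminus(\Sigma\cup\{x\})\big)\times_{\Cov(\Gm)}\Cov\big(\mathbb A^1\setminus\{a_j\}\big).$$
Here the last two categories consist of algebraic covers over the untilt at $x$, and the functors to $\Cov(\Gm)$ take the Kummer cover in $w=\xi/\pi^{u+1}$ at $x$ and at $\infty$. The equivalence holds in families and preserves local monodromies.
\end{prop}

\begin{proof}
By Corollary \ref{kummer}, a cover is Kummer on a long annulus around the cluster and on small punctured discs around the $x_j$. Cut along the annulus. The outer part extends as a Kummer cover towards $x$. By Lemma \ref{compare}, the inner part corresponds to a cover of an ordinary disc with holes which is Kummer near each boundary. Such a cover extends uniquely to a branched cover of $\mathbb P^1$, and this is algebraic by GAGA. Each step works in families and is reversible, by Lemma \ref{annulus}(2) and the theorem of Dwork and Robba.
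\end{proof}

Let $E=\prod_\ww E_\ww$ be an \'etale $F$-algebra. Let $\cU$ be the space of divisors on $X\otimes E$ which have a given degree $k_\ww\ge2$ on each component, and whose points have distinct images in $X$. Their equations form an $E^\times$-torsor $\widetilde\cU\to\cU$. A \emph{local loop} in $\cU$ is one along which the images of all the points form a single cluster with fixed centre. Statements about local loops are to be read in an arbitrary finite quotient of $\pi_1(\cU)$, with the bound on the shape and the level chosen accordingly.

\begin{lem}\label{pi_one}
The space $\Conf_k$ of $k$ distinct ordered points of $X$ is connected, and $\pi_1(\Conf_k)\to\Gamma_F^k$ is surjective. The space $\cU$ is connected, the monodromy $\pi_1(\cU)\to\widehat{E^\times}$ of $\widetilde\cU$ is surjective, and its kernel is normally generated by local loops.
\end{lem}

\begin{proof}
The fibres of $\Conf_k\to\Conf_{k-1}$ are connected. By Proposition \ref{loc_const}, a cover which splits on one fibre splits on all of them, and so comes from the base. Hence the homotopy sequence is right exact. By (F1) the fundamental group of a fibre modulo inertia is $\Gamma_F$, and by Corollary \ref{kummer} inertia is generated by local loops. By induction, $\pi_1(\Conf_k)$ modulo local loops is $\Gamma_F^k$.

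It follows that $\cU$ is connected, and that $\pi_1(\cU)$ modulo the local loops which fix every point is $\prod_\ww\Gamma_{E_\ww}\wr S_{k_\ww}$. The other local loops give transpositions, and the quotient by these is $\prod_\ww\Gamma_{E_\ww}^{\mathrm{ab}}$. An equation of a sum of points is a product of equations, so we conclude by (F2).
\end{proof}

\section{The character formula}\label{sec_char}

\subsection{The numbers $z_\chi$}
We allow $\Gamma_F$ to act on $G$, and view $G$ as an \'etale group scheme. Fix a generator of $\widehat\ZZ(1)$ and use it to identify $\Hom(\widehat\ZZ(1),G)$ with $G$. Through this identification $\Gamma_F$ acts on the conjugacy classes, on the centre of the group algebra and on $\Irr(G)$. A \emph{marked point} of $X$ is a point together with an embedding of $\overline F$ into its untilt. The local monodromy at a marked point is a conjugacy class of $G$. For distinct marked points $x_i$ and central elements $c_i$ put
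$$\cN_F(c_1,\dots,c_n)=\sum_\rho|\Aut\rho|^{-1}\prod_ic_i(g_i),$$
where $\rho$ runs over the $G$-torsors on $X\setminus\bigcup x_i$ and $g_i$ is the monodromy at $x_i$.

By Proposition \ref{loc_const} and Lemma \ref{pi_one}, this sum is finite and depends neither on the points nor on their markings. Placing the points in a cluster and applying Proposition \ref{glue} gives $\cN_F(c_1,\dots,c_n)=\cN_F(c_1\cdots c_n)$. So there are unique numbers $z_\chi(F)$ such that
\begin{equation}\label{def_z}
\cN_F(c_1,\dots,c_n)=\sum_\chi z_\chi(F)\,\omega_\chi(c_1)\cdots\omega_\chi(c_n).
\end{equation}
Changing one of two markings shows that $z_\chi(F)=0$ unless $\chi$ is fixed by $\Gamma_F$.

Let $\chi$ be fixed by $\Gamma_F$. The \emph{$\chi$-weight} of a torsor is $|\Aut\rho|^{-1}\prod\overline\chi(g_i)$, where the product is over all punctures. Note that $\sum_g\overline\chi(g)g$ is $h_\chi$ times the central idempotent of $\chi$. Consider a connected surface glued along some punctures from ordinary punctured surfaces and punctured curves $X\otimes F_j$, with at least one puncture left. Its groupoid of torsors is by definition a fibre product, as in Proposition \ref{glue}. By \eqref{frobenius}, \eqref{def_z} and the orthogonality relations, the total $\chi$-weight of its torsors is
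\begin{equation}\label{glued}
h_\chi^{-\epsilon}\prod_jz_\chi(F_j),
\end{equation}
where $\epsilon$ is the Euler characteristic obtained by counting each $X\otimes F_j$ as a torus.

\subsection{A family of cyclic covers}\label{sec_family}
We use two isogenies $\phi$ of a torus $\Res_{E/F}\Gm$.
\begin{itemize}
\item[(a)] $E=F$ and $\phi(y)=y^m$, for any $m\ge2$.
\item[(b)] $m$ is a power of an odd prime $\ell$, $E=F\otimes_\QQ\QQ(\zeta)$ with $\zeta$ a root of unity of order $m$, and $\phi(y)=y^c\varsigma(y)$. Here $c>1$ is such that $-c$ is a primitive root modulo $\ell^2$, and $\varsigma(\zeta)=\zeta^{-c}$.
\end{itemize}
In case (b) the degree of $\phi$ is $c^{m-m/\ell}-1$, whose $\ell$-part is $m$. So the $\ell$-part of $\ker\phi$ is the constant group $A=\langle\zeta\rangle$.

Let $\mathcal L=\OO(2)$ on $X\otimes E$, and let $\widetilde\cU\to\cU$ be as in Lemma \ref{pi_one}, formed with the sections of the line bundle $\phi(\mathcal L)$. For $s\in\widetilde\cU$ let $Y_s$ be the branched cover $\{y\in\mathcal L:\phi(y)=s\}$ of $X$. In case (b) we divide it by the part of $\ker\phi$ of order prime to $\ell$. Then $Y_s$ has degree $m$ and is totally ramified at the images of the zeros of $s$. An element $e\in E^\times$ gives an isomorphism $Y_s\cong Y_{\phi(e)s}$. Let $\Omega_s$ be the finite set of isomorphism classes of $G$-torsors on $Y_s$ with its ramification points removed. By Proposition \ref{loc_const} the group
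$$\cB=\pi_1(\cU)\times_{\widehat{E^\times},\,\phi}\widehat{E^\times}$$
acts on $\Omega_s$ and preserves $\chi$-weights. In case (b) it contains $A$ as a central subgroup acting by deck transformations.

Let $t$ be a section of $\mathcal L$ and let $e\in E^\times$. If we spread the zeros of $e\phi(t)$ into clusters of large level, then the resulting divisor has an equation $s$ close to $e\phi(t)$. By (F3), away from the clusters $Y_s$ is then the constant cover attached to $\phi^{-1}(e)$.

\begin{lem}\label{mult}
Let $\chi$ be fixed by $\Gamma_F$. If $F'/F$ is Galois, or if $F'=F(\pi^{1/m})$, then $z_\chi(F')=z_\chi(F)^{[F':F]}$.
\end{lem}

\begin{proof}
By Lemma \ref{pi_one} the space $\widetilde\cU/\phi(E^\times)$ is connected, so the total $\chi$-weight of $\Omega_s$ does not depend on $s$. Take $s$ close to $e\phi(t)$, where all zeros of $t$ lie over one point of $X$. Let $\prod F_j$ be the \'etale algebra attached to $e$. By Proposition \ref{glue} and \eqref{glued}, $\prod z_\chi(F_j)$ does not depend on $e$.

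By Hilbert's Theorem 90, every cyclic extension of prime degree occurs in case (a) with $m=2$ or in case (b) with $m=\ell$. In both cases $e=1$ gives the split algebra. As $\Gamma_F$ is prosolvable, this settles the Galois case. For $F(\pi^{1/m})$ compare $e=\pi$ with $e=1$ in case (a), and note that $F[y]/(y^m-1)$ is a product of Galois extensions.
\end{proof}

\begin{lem}\label{power}
Assume that $\Gamma_F$ acts trivially on $G$ and that $\mu_M\subset F$, where $M=(2|G|)!$. Then $z_\chi(F)=p^{j[F:\Qp]}$ for some integer $j\ge0$ such that $p^j$ divides $|G|$.
\end{lem}

\begin{proof}
Put $N=[F:\Qp]$. We claim that $\sum_\chi z_\chi(F)=|\Hom(\Gamma_F,G)|/|G|$ equals $f(p^N)$. Here $f$ is a polynomial which does not depend on $F$, satisfies $f(1)=|\Irr(G)|$, and has $p^{\deg f}$ dividing $|G|$. Granting this, Lemma \ref{mult} gives $\sum_\chi z_\chi(F)^k=f(p^{Nk})$ for all $k\ge1$. This also holds for $k=0$, with $0^0=1$. The lemma then follows from the Vandermonde determinant.

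If $p\nmid|G|$ then the homomorphisms are tame and correspond to commuting pairs, so the claim is clear. Otherwise $\mu_{2p}\subset F$ and $N$ is even. By Jannsen--Wingberg \cite{JW}, and by Diekert \cite{Die} for $p=2$, the group $\Gamma_F$ has the following presentation. It has generators $a,b,x_0,\dots,x_N$, the $x_i$ generate a normal pro-$p$ subgroup, and
$$b^a=b^q,\qquad x_0^a=\big((x_0b)_p\big)^g\,x_1^{p^s}[x_1,x_2]\cdots[x_{N-1},x_N].$$
Here $(\cdot)_p$ is the $p$-part, $p^s$ is the number of $p$-power roots of unity in the maximal tame extension, and $a$ acts on them by $g$. In our case $p^s$ and $g-1$ are divisible by the $p$-part of $|G|$, and $q-1$ by its prime-to-$p$ part.

The image of $\Gamma_F$ or of $\ZZ^2$ in $G$ has a normal Sylow $p$-subgroup. By M\"obius inversion it is therefore enough to treat a subgroup $H$ with a normal Sylow $p$-subgroup $P$, and to show that $|\Hom(\Gamma_F,H)|$ is a polynomial as above with value $|\Hom(\ZZ^2,H)|$ at $1$. By the formula of Frobenius,
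$$|\Hom(\Gamma_F,H)|=\sum_{a,b,x}\ \sum_{\theta\in\Irr(P)}h_\theta^{N-1}\,\theta\big((xb)_p^{-1}x^a\big),$$
where $x\in P$, $a\in H$, and $b$ is a $p'$-element commuting with $a$. This is a polynomial in $p^N$. Its value at $1$ counts the triples with $x^a=(xb)_p$.

This equation forces $x$ to commute with $b$. Indeed, by induction applied to $P/Z(P)$ we can write $x=x'x''$ with $x'\in C_P(b)$ and $x''\in[Z(P),b]$, and then $x^a=(xb)_p=x'$. So the triples correspond to the commuting pairs $(a,xb)$.
\end{proof}

\subsection{Logarithmic derivatives}
Let $A=\langle\zeta\rangle$ be cyclic of order $m$, a power of an odd prime $\ell$. Let $R=\ZZ_\ell[y]/(y^m-1)$ be its $\ell$-adic representation ring. Let $A$ be central in a profinite group $\cB$. A representation $V$ of $\cB$ with finite image decomposes into $A$-isotypic parts $V_i$. For $b\in\cB$ put
$$\partial V(b)=\sum_i\det(b\mid V_i)\otimes y^i\in(\QQ_\ell/\ZZ_\ell)\otimes R,$$
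where we take the $\ell$-part of the determinant and write it additively. Then $\partial$ is additive, and $\partial(V\otimes V')=V|_A\,\partial V'+V'|_A\,\partial V$.

Let $\Psi$ be a $\ZZ_\ell$-linear combination of representations whose rank is a unit. As $R$ is local, we can define a homomorphism
$$\dlog\Psi=(\Psi|_A)^{-1}\partial\Psi\colon\ \cB\to(\QQ_\ell/\ZZ_\ell)\otimes R.$$
The operation $\dlog$ turns products into sums. We identify $\Psi$ with its character. For a pro-$\ell$ element $b$, pulling back to $A\times\ZZ_\ell$ shows that
\begin{equation}\label{depends}
\dlog\Psi(b)\text{ depends only on the function }(\alpha,j)\mapsto\Psi(\alpha b^j)/\Psi(\alpha).
\end{equation}
We write $o(\alpha)$ for the order of $\alpha\in A$.

\begin{lem}\label{dlog}
Let $\delta\in1+\ell^2\ZZ_\ell$, and let $f\in R^\times$ satisfy $f(\alpha)=\delta^{m/o(\alpha)}$ for all $\alpha\in A$. If $\dlog f(\zeta)=0$ then $m$ divides $\log\delta$.
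\end{lem}

\begin{proof}
The hypothesis says that $yf'/f=0$ in $R/m$. Put
$$g=1+(1-1/\ell)\sum_{1<j\mid m}\ \sum_{0\le i<j}y^{im/j}.$$
Then $g(\alpha)=m/o(\alpha)$ and $\ell g\in R$, so $f=\exp(g\log\delta)$. The coefficient of $y$ in $yf'/f$ is therefore $(1-1/\ell)\log\delta$.
\end{proof}

\subsection{The product formula}

\begin{thm}\label{formula}
Under the assumptions of Lemma \ref{power}, $z_\chi(F)=p^{[F:\Qp]d(\chi)}$. In other words, Theorem \ref{intro_D} holds.
\end{thm}

\begin{proof}
By Krasner's lemma and weak approximation there is a number field $\KK\supseteq\QQ(\mu_M)$ all of whose completions above $p$ are isomorphic to $F$. We use one root of unity in $\KK$ to normalise monodromies at all places. This choice does not affect $z_\chi$, since $z_\chi$ is rational and Galois conjugate characters have Galois conjugate $z_\chi$.

Let $G'$ be cyclic of order $h=h_\chi$ and let $\chi'$ be its trivial character, so that $h_{\chi'}=h$. Let $\vv$ be a finite place of $\KK$. By local class field theory the numbers $z$ attached to the $h$ characters of $G'$ add up to $h|h|_\vv^{-1}$. By Lemma \ref{power} each is at most $|h|_\vv^{-1}$, so $z_{\chi'}(\KK_\vv)=|h|_\vv^{-1}$. Put
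$$\delta_\vv=z_\chi(\KK_\vv)/z_{\chi'}(\KK_\vv).$$
This is a power of the residue characteristic of $\vv$, and it is $1$ if $\vv\nmid|G|$. So it is enough to prove that $\delta=\prod_\vv\delta_\vv$ equals $1$.

Choose a prime $\ell\equiv1\pmod M$, unramified in $\KK$ and larger than $|G|^{4+[\KK:\QQ]}$. Embed the character values into $\ZZ_\ell$. Let $m$ be a power of $\ell$, and consider case (b) of \S\ref{sec_family} over $\KK_\vv$. For $b\in\cB$ let $\Psi_\chi(b)$ be the total $\chi$-weight of the fixed points of $b$ in $\Omega_s$. This is a $\ZZ_\ell$-linear combination of permutation characters, and its rank is a unit by \eqref{glued}. Put
$$\Lambda_\vv=\dlog\Psi_\chi-\dlog\Psi_{\chi'}.$$

We compute these characters as follows. Let a procyclic pro-$\ell$ group act on a finite groupoid whose automorphism groups have order prime to $\ell$. By the Schur--Zassenhaus theorem, each fixed isomorphism class has a unique equivariant structure up to isomorphism. On a connected surface the automorphism groups have order less than $\ell$, so all automorphisms are equivariant. Hence $\Psi_\chi(b)$ is the weight of the groupoid of equivariant objects, and the formation of this groupoid commutes with fibre products. For a deck transformation the equivariant torsors are the torsors on the quotient. Their local monodromies are unchanged, because $\ell\equiv1\pmod M$. Thus \eqref{glued} gives
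\begin{equation}\label{on_A}
\Psi_\chi(\alpha)/\Psi_{\chi'}(\alpha)=\delta_\vv^{m/o(\alpha)},\qquad\alpha\in A.
\end{equation}

\emph{Step 1: $\Lambda_\vv$ factors through the second projection $\cB\to\widehat{E^\times}$.} By Lemma \ref{pi_one} we have to show that $\Lambda_\vv$ kills the local loops based at sections $s$ close to $e\phi(t)$, for every $e$. By Proposition \ref{glue} these loops act through an ordinary braid group. It is generated by Dehn twists $T$ around pairs of points, and by half twists whose squares are of this form. Since $\ell$ is odd, it is enough to treat $T$.

Cut $Y_s$ along the preimage of the curve of $T$ into an inner part $Y_1$ and an outer part $Y_2$. The element $\alpha T^{Mj}$ acts on $Y_2$ by $\alpha$, and on $Y_1$ by some $\alpha_1\in A$. Both permute the circles of the cut in the same way. The twisting along these circles is by a multiple of $M$, so it is invisible to the torsors. The equivariant torsors are therefore the torsors on the surface glued from $Y_1/\langle\alpha_1\rangle$ and $Y_2/\langle\alpha\rangle$. By \eqref{glued} and Lemma \ref{mult}, the quotient $\Psi_\chi/\Psi_{\chi'}$ takes the value $\delta_\vv^{m/o(\alpha)}$ at $\alpha T^{Mj}$, for all $j$. So $\Lambda_\vv(T)=0$ by \eqref{depends}.

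\emph{Step 2: $\Lambda_\vv$ is a local component of a global character.} Consider the $A$-cover $Y_0$ of $\mathbb A^1$ branched at $0,1,\dots,c$ and trivialised at $\infty$. We prescribe its local monodromies to be those obtained by spreading out the $c+1$ zeros of $\phi(t)=t^c\varsigma(t)$ which come from one simple zero of $t$. It has no automorphisms, so it is defined over the field $\mathbb E=\KK(\zeta)$. Glue $Y_0$, along its $m$ punctures above $\infty$, to a second copy of $Y_0$. Let $\Gamma_{\mathbb E}$ act on the torsors on the first copy only. This makes sense because $\mu_M\subset\KK$, so that it acts trivially on Kummer torsors. Counting fixed points with $\chi$-weights gives a character $\Theta_\chi$ of $A\times\Gamma_{\mathbb E}$. Let $\Lambda$ be the restriction of $\dlog\Theta_\chi-\dlog\Theta_{\chi'}$ to $\Gamma_{\mathbb E}$. We have $E=\prod_{\ww\mid\vv}\mathbb E_\ww$, and we claim that
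\begin{equation}\label{global}
\Lambda_\vv|_{\mathbb E_\ww^\times}=\Lambda\circ\Art_\ww .
\end{equation}

Let $t$ have one simple zero $x$ on the component $X\otimes\mathbb E_\ww$, and let all its other zeros lie over a fixed point $x'\in X$. Spread the zeros of $\phi(t)$ into a cluster of shape $(0,\dots,c)$ at the image of $x$ and a fixed cluster at $x'$. Now let $x$ move, together with the primitive element which is the centre of its cluster. The choices of primitive element form a connected space. So every pro-$\ell$ element $e$ of $\widehat{\mathbb E_\ww^\times}$ is the monodromy of $t$ along such a pro-$\ell$ loop, and by (F2) the image $\gamma$ of this loop in $\Gamma_{\mathbb E_\ww}$ lifts $\Art_\ww(e)$. The loop defines an element $b\in\cB$ above $e$, which respects the trivialisation of $Y_s$ away from the clusters.

By Proposition \ref{glue}, $Y_s$ is glued from $Y_0$, from $m$ copies of the twice punctured curve $X$, and from a fixed connected surface. The element $b$ acts on the torsors on $Y_0$ through $\gamma$, and trivially on the torsors on the fixed surface. On the twice punctured curve there are $|G|^4z_{1}(\KK_\vv)<\ell$ torsors framed at both punctures. So $b$ acts trivially on these as well.

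Hence $\Psi_\chi(\alpha b^j)$ is obtained by pairing two class functions on $G^{m/o(\alpha)}$. The first counts the $\alpha\gamma^j$-equivariant torsors on $Y_0$. The second counts the torsors on the quotient of the rest by $\alpha$. As in \eqref{glued}, the second is a non-zero multiple of $\chi\otimes\dots\otimes\chi$, and it does not depend on $j$. The same description applies to $\Theta_\chi(\alpha\gamma^j)$, with a different multiple. Therefore
$$\Psi_\chi(\alpha b^j)/\Psi_\chi(\alpha)=\Theta_\chi(\alpha\gamma^j)/\Theta_\chi(\alpha),$$
and likewise for $\chi'$. Now \eqref{global} follows from \eqref{depends}.

\emph{Step 3.} The field $\mathbb E$ is totally complex, so \eqref{global} and Artin reciprocity give $\sum_\vv\Lambda_\vv(\zeta)=0$. By \eqref{on_A} this says that $\dlog f(\zeta)=0$, where $f(\alpha)=\delta^{m/o(\alpha)}$. Lemma \ref{dlog} applied to $\delta^{\ell(\ell-1)}$ shows that $m$ divides $\ell\log\delta$. As $m$ is an arbitrary power of $\ell$, the positive rational number $\delta$ is a root of unity. So $\delta=1$.
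\end{proof}

\begin{cor}\label{twisted}
Let $\Gamma_F$ act arbitrarily on $G$. If $m$ is sufficiently divisible and $F'$ is a finite unramified extension of $F(\pi^{1/m})$, then $z_\chi(F')=p^{[F':\Qp]d(\chi)}$ for every $\chi$ fixed by $\Gamma_F$.
\end{cor}

\begin{proof}
Apply Theorem \ref{formula} to a large Galois extension of $F$. By Lemma \ref{mult}, $z_\chi(F)$ is $p^{[F:\Qp]d(\chi)}$ times a root of unity. Take $m$ divisible by its order and apply Lemma \ref{mult} twice more.
\end{proof}

\section{Covers with many branch points}\label{sec_many}

In this section $H$ is a finite group, and all inertia groups have order prime to $p$. We write $m$ for the prime-to-$p$ part of $|H|$. The branch points are $x_i=\kappa(a_i)$ for $1\le i\le n$, where $v(a_i)=v(a_i-a_j)=1$ for $i\ne j$. Put $\xi_i=\pi-[a_i]$ and $D_i=\bigcup_{u>0}D(x_i,u)$. By \eqref{chart} the sets $\kappa^{-1}(D_i)$ are distinct residue discs at the Gauss point $\eta$ of the circle $v(t)=1$.

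\begin{defi}
The point $x_i$ is \emph{$\eps$-central} for an $H$-torsor $Z$ on $X\setminus\bigcup x_j$ if, for each component of $Z$ over $D(x_i,\eps)\setminus x_i$, its inertia groups are central in its stabiliser.
\end{defi}

\begin{prop}\label{harnack}
Suppose that $Z$ extends to a family $\cZ$ of $H$-torsors in which the branch points range over $\prod D_i$. Then the number of points $x_i$ which are not $\eps$-central is bounded in terms of $F$, $|H|$ and $\eps$.
\end{prop}

\begin{proof}
Fix a rational $\theta$ with $0<5m\theta\le\min(\eps,1)$. In this proof ``bounded'' means bounded in terms of $F$, $|H|$ and $\theta$.

Let $z\in Z$ lie over $y\notin D(x_i,\theta)$. Keep $y$ and the other branch points fixed, and let the $i$-th branch point move in $D(x_i,u)$. Let $\delta^i_K(z)$ be the infimum of those $u\ge\theta$ for which the resulting monodromy group at $z$ lies in $K$. By Lemmas \ref{subharm}, \ref{param} and \ref{uniform}, the function $\delta_K^i$ is bounded and continuous, and it is subharmonic in the chart $\kappa$.

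By Lemma \ref{uniform}, Corollary \ref{kummer} and (F3), there is a bounded $L$ with the following property. For $j\ne i$ and $y\in D_j$, the restriction of $\cZ$ to $(D(y,L)\setminus x_j)\times D(x_i,\theta)$ comes from the second factor after adjoining $\xi_j^{1/m}$. This has two consequences. First, $\delta^i_K$ is constant on the components of $Z$ over $D(y,L)\setminus x_j$. Second, on a component over $D(x_j,L)\setminus x_j$ we have $\delta^i_K=\theta$ if $K$ is the centraliser of the inertia group.

Fix a point $z_0$ above $\eta$. For each $j$ lift the segment from $\eta$ towards $a_j$ to a path starting at $z_0$. This path lies in a component $W_j$ of $Z$ over $D_j\setminus x_j$. Let $K_j$ be the centraliser of all inertia groups of $W_j$.

\emph{Step 1: for fixed $i$, we have $\delta^i_{K_j}(z_0)<3\theta$ for all but boundedly many $j$.} Suppose that this fails for some $j\ne i$. Then $\delta_K^i(z_0)\ge3\theta$ for the centraliser $K$ of one inertia group of $W_j$. Since $W_j$ is connected, $\delta^i_K$ takes every value in $(\theta,3\theta)$ on it. It is enough to bound the number of such $j$ for each $K$.

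Divide $[\theta,3\theta]$ into $|H|+1$ intervals of length $2\gamma$. The interior of one of them, say with midpoint $r$, contains no value of $\delta^i_K$ above $\eta$. For real $u$ define a function on the base by
$$\Phi_u(y)=\sum_{g\in H}\max\big(\delta^i_K(gz),u\big),\qquad z\text{ above }y.$$
It is locally constant near the points $x_j$ with $j\ne i$, so it extends across them. In the chart it is subharmonic away from $D(x_i,\theta)$. The difference $\Phi_{r-\gamma}+\Phi_{r+\gamma}-2\Phi_r$ vanishes at $\eta$. It is at least $\gamma$ at a point $y\in D_j$ above which $\delta^i_K$ takes the value $r$. Since $\Phi_{r\pm\gamma}(y)\le\Phi_{r\pm\gamma}(\eta)$, we get
$$\Phi_r(y)\le\Phi_r(\eta)-\gamma/2.$$
As $\Phi_r$ is constant on $D(y,L)$, we may take $y$ at bounded distance from $\eta$ in the chart. By convexity, the slope of $\Phi_r$ at $\eta$ towards $D_j$ is negative and bounded away from zero.

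The slopes at $\eta$ towards $0$, $\infty$ and $D_i$ are bounded above, because $\Phi_r$ is bounded and convex along annuli of fixed length in these three directions. All other slopes are non-positive. Since the sum of the slopes is non-negative, Step 1 follows.

All but boundedly many of the subgroups $K_i$ are equal to $K_j$ for more indices $j$ than the bound in Step 1. Hence
\begin{equation}\label{own}
\delta^i_{K_i}(z_0)<3\theta
\end{equation}
for all but boundedly many $i$.

\emph{Step 2: \eqref{own} implies that $x_i$ is $\eps$-central.} Write $K=K_i$ and $W=W_i$. By continuity there is a rational $u\in(0,\theta)$ such that $\delta^i_K<3\theta$ at a point of $W$ above the Gauss point of $D(x_i,u)$. The stabiliser of $W$ normalises $K$, so this holds at all such points.

Consider the bidisc $v(b),v(s)\ge(1+u)/m$. Pull back $\cZ$ to it by taking $\xi_i+[b]^m$ as the point of $X$ and $\xi_i+[b]^m-[b+s]^m$ as the $i$-th branch point. The equation of the branch point becomes an $m$-th power. So the pullback extends to a torsor on the whole bidisc, and along $b+s=0$ it carries the action of $\mu_m$ by inertia. Let $S$ be the part of its restriction to $s=0$ which lies above $W$.

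When $b$ is the Gauss point, the disc $v(s/b)\ge3\theta$ moves the branch point within $D(x_i,3\theta)$. So at the Shilov points of $S$ the monodromy groups over this disc lie in $K$. Let $\BB'$ be the disc $v\ge(1+u)/m+4\theta$, and let $S'$ be a connected component of $S|_{\BB'}$. By Lemma \ref{subharm} and (F3), the tautological reduction of the torsor to $K$ over $S'\times\{0\}$ extends over $S'\times\BB'$.

Restrict this reduction to $s=-b$. Inertia then gives one $K$-conjugacy class of homomorphisms $\mu_m\to H$. At a point of $S'$ above $b=0$ it is the class of the local monodromy at that point, which $K$ centralises. So all these points have the same local monodromy $\iota$, and the stabiliser of $S'$ centralises $\iota$. By the argument of Lemma \ref{param}, this stabiliser and $\iota(\mu_m)$ generate the stabiliser of the corresponding component of $Z$ over $D(x_i,u+4m\theta)\setminus x_i$. Since $u+4m\theta\le\eps$ and all components are conjugate, we are done.
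\end{proof}

The \emph{neck} of $X$ is the annulus $5/4\le v(\pi)\le4q/5$. We say that $Z$ is \emph{tame on the neck} if it is Kummer in $\pi$ there, with components of degree prime to $p$.

\begin{prop}\label{dichotomy}
Let $\eps$ be sufficiently small in terms of $F$ and $|H|$. Let $Z$ be a connected $H$-torsor for which all $x_i$ are $\eps$-central. Then either $Z$ is tame on the neck, or its monodromy group over some disc is a non-trivial normal $p$-subgroup of $H$.
\end{prop}

\begin{proof}
Let $z\in Z$ lie above $y$ and let $u\ge2\eps$. If $y$ lies in no $D(x_i,2\eps)$, let $H_z(u)$ be the monodromy group at $z$ over $D(y,u)$. Next suppose that $y\in D(x_i,\eps)$. The component of $Z$ through $z$ over $D(x_i,\eps)\setminus x_i$ has central local monodromy. Twisting it by the Kummer torsor $\xi_i^{1/m}$ through the inverse of this monodromy gives a torsor which extends across $x_i$. We use the twisted torsor to define $H_z(u)$. The two definitions agree where both apply, because $\xi_i^{1/m}$ splits on discs which avoid $x_i$.

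Let $\delta_K(z)=\inf\{u\ge2\eps:H_z(u)\subseteq K\}$. Apply Lemmas \ref{subharm} and \ref{param} to the map $(t,s)\mapsto\pi-[t]-[t^{1+2\eps}s]$, taking $\eps\in\ZZ[1/p]$. We find that $\delta_K$ is continuous and that $v(t)\delta_K$ is subharmonic in the chart. The function $\delta_K$ is locally constant near the branch points, so it attains a maximum $\delta_{\max}$. Since $v(t)$ is harmonic, the maximum principle applies to $v(t)(\delta_K-\delta_{\max})$. It shows that $\delta_K$ is constant.

As this holds for all $K$, there is a $u\in(2\eps,3\eps)$ such that $P=H_z(u)$ does not depend on $z$. Hence $P$ is normal in $H$. It is a $p$-group by Lemma \ref{uniform}(1).

Suppose that $P=1$. By \eqref{chart} and Lemma \ref{annulus}(1), applied to the annulus $1<v(t)<q$ with $c=3\eps q$, the pullback $\kappa^*Z$ is isomorphic over the neck to the pullback of a tame Kummer torsor. Both torsors split on the discs $D(y,3\eps)$. The preimages of these discs under $\kappa$ are connected and contain the fibres of $\kappa$. So the isomorphism descends.
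\end{proof}

We now choose the branch points generically. Let $C_0$ be a complete algebraically closed field containing an element $\varpi$ of valuation $1$. Let $C$ be the completed algebraic closure of $C_0(a_1,\dots,a_n)$ for the Gauss valuation with $v(a_i)=1$.

\begin{prop}\label{divisible}
Fix $F$, $H$, $\eps$ and $j$, and let $n$ be a sufficiently large power of $p$. Let $f$ be a $\overline\ZZ_p$-valued function on the isomorphism classes of $H$-torsors, invariant under the automorphisms of $C/C_0$ which permute the $x_i$. Then the sum of $f$ over the torsors for which some $x_i$ is not $\eps$-central is divisible by $p^j$.
\end{prop}

\begin{proof}
The image of $x=(x_i)$ in $(\Spd\breve F)^n\times\Spa C_0$ is $\Spa(C,\OO_C)/\mathcal G$, where $\mathcal G$ is the profinite group of automorphisms of $C/C_0$ fixing $x$. The subgroup $\mathcal P$ acting trivially on the residue field is pro-$p$, because $C$ and $C_0$ have the same value group; see \cite[\S21]{Sch} for both facts.

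A point of $\prod D_i$ over $C'\supseteq C$ has the form $x'=(\kappa a_i')$, where $a'_i/\varpi$ and $a_i/\varpi$ have the same residue. So there are $C_0$-embeddings $C\to C'$ which send $x$ to $x'$ and induce the given map on residue fields, and they form one $\mathcal P$-orbit. Thus $\prod D_i$ maps to $\Spa(C,\OO_C)/\mathcal P$, and its fundamental group acts on torsors through $\mathcal P$.

Suppose that the $\mathcal P$-orbit of $Z$ has fewer than $p^j$ elements. Frame $Z$ at the point $\kappa(\varpi)$. By Proposition \ref{loc_const} it extends to a family over a cover of $\prod D_i$ of degree at most $p^j|H|$. We may view this as a family of covers of degree at most $p^j|H|^2$ parametrised by $\prod D_i$ itself. Apply Proposition \ref{harnack} to the associated torsor under a symmetric group. It shows that at most $c$ of the $x_i$ are not $\eps$-central for $Z$, where $c$ does not depend on $n$.

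The set of indices which are not $\eps$-central is constant on $\mathcal P$-orbits. So the torsors with more than $c$ such indices contribute a multiple of $p^j$. For the others we use an automorphism of $C$ which permutes the $a_i$ cyclically. The sum of $f$ over the torsors with a given set of such indices is unchanged when this set is rotated. The orbit of a non-empty set with at most $c$ elements has size a power of $p$ which is at least $n/c$. So these torsors also contribute a multiple of $p^j$ once $n\ge cp^j$.
\end{proof}

\section{Blocks}\label{sec_blocks}

We return to the notation of the introduction. The following cancellation is standard, see \cite{KR}.

\begin{lem}\label{cancel}
Let $H$ be a subgroup of $(G/Q)\rtimes\langle f\rangle$, where $f\in\Aut(G)$ stabilises $Q$. If $H$ has a non-trivial normal $p$-subgroup $P\subseteq G/Q$, then the sum of $(-1)^{|\sigma|}$ over the $H$-invariant chains is zero.
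\end{lem}

\begin{proof}
We may assume that $Q=1$. The sum does not change if we drop the normality condition on chains. Indeed, the condition is empty if the last term is elementary abelian. The chains with any other last term cancel in both sums, by multiplying the smaller terms with its Frattini subgroup. Now every $H$-invariant $p$-subgroup $P'$ is normalised by $P$. So $P'\le P'P\ge P$ contracts the poset of non-trivial $H$-invariant $p$-subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_B}]
Write $\tau=(f,\tau_0)$ and $|Q|=p^{d_0}$. Let $G_\lambda$ be the stabiliser of $\lambda$, and put
$$I=G_\lambda/\ker\lambda,\qquad Z=Q/\ker\lambda,\qquad \bar I=I/Z.$$
Then $Z$ is central in $I$ and cyclic, say of order $r$. The group $\bar I$ acts on the chains of $G$. Let $e_B$ be the block idempotent. Discard its terms outside $G_\lambda$, and let $e\in\overline\ZZ_p[I]$ be the image of what is left. It is central and supported on $p'$-elements. Let $e_\sigma$ be the part of $e$ supported on $I_\sigma$.

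By Clifford theory, the $G$-orbits of pairs $(\sigma,\psi)$ with $\psi$ over a conjugate of $\lambda$ correspond $\tau$-equivariantly to the $I$-orbits of pairs $(\sigma,\psi')$ with $\psi'\in\Irr(I_\sigma)$ over $\lambda$. We have $p^{d(\psi')}/r=p^{d(\psi)-d_0}$. Moreover, $\omega_{\psi'}(e_\sigma)$ is the value of $\omega_\psi$ on the part of $e_B$ supported on $G_\sigma$. By the definition of block induction, its residue is $1$ if the block of $\psi$ induces to $B$, and $0$ otherwise.

\emph{Step 1: the choice of fields.} Every element of $\mathcal H$ is the Frobenius of an unramified extension $F(\mu_{|G|})/F$, for some finite $F/\Qp$. To see this, lift it to an automorphism of $\Qp^{\mathrm{ur}}(\mu_{|G|})$ inducing a positive power of Frobenius, and take the fixed field. So we can choose $F$, and an unramified action of $\Gamma_F$ on $G$ through $\langle f\rangle$, such that Frobenius acts on characters as $\tau$. Since $\lambda$ is fixed, $Z\cong\mu_r$ as a group scheme.

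Each $f$-stable $I$-orbit of chains gives an unramified form of $I_\sigma$. Its torsors are the $I$-torsors equipped with an invariant chain in that orbit. After a totally ramified extension of $F$, Corollary \ref{twisted} applies to all these forms over the unramified extensions $F_k/F$ of every degree $k$. We only use $k$ congruent to $1$ modulo the orders of $f$ and $\tau_0$.

Put $N=[F:\Qp]$, and let $e_\lambda=r^{-1}\sum_{z\in Z}\lambda(z)^{-1}z$. For $n$ a power of $p$ define
$$S_k(n)=r^{-kN}\sum_\sigma(-1)^{|\sigma|}\cN_{F_k}(e_\lambda,e_\sigma,\dots,e_\sigma).$$
Here $\sigma$ runs over the stable orbits, the count is for the form of $I_\sigma$, and $e_\sigma$ occurs $n$ times. Let $m_d$ be the sum in the statement of the theorem. By \eqref{def_z} and Corollary \ref{twisted} we have, $p$-adically,
\begin{equation}\label{limit}
\lim_{n\to\infty}S_k(n)=\sum_dm_d\,p^{kN(d-d_0)}.
\end{equation}
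It is enough to show that this limit does not depend on $k$.

\emph{Step 2: the geometric side.} Take the generic points $x_1,\dots,x_n$ of Proposition \ref{divisible}, and insert $e_\lambda$ at $x_0=\kappa(\varpi)$. We group the $I$-torsors by their images $\rho$. These are $\bar I$-torsors on $X\setminus\{x_1,\dots,x_n\}$ with inertia of order prime to $p$. Let $g_i\in I$ be the $p'$-element lifting the monodromy of $\rho$ at $x_i$.

Consider the lifts of $\rho$ with monodromy $g_i$ at $x_i$ and with monodromy some $z\in Z$ at $x_0$. Two lifts differ by a $\mu_r$-torsor branched at most at $x_0$. Such a torsor is unramified, since its branch divisor has degree divisible by $r$. So $z$ is unique, and we put $c(\rho)=\lambda(z)^{-1}$. If there is no lift we put $c(\rho)=0$. When lifts exist, their number weighted by automorphisms is $|F_k^\times/F_k^{\times r}|/|\mu_r(F_k)|=r^{1+kN}$, by (F1). Hence
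\begin{equation}\label{geom}
S_k(n)=\sum_\rho\frac{c(\rho)}{|\Aut\rho|}\prod_{i=1}^ne(g_i)\sum_{\sigma}(-1)^{|\sigma|},
\end{equation}
where the inner sum is over the chains invariant under the monodromy group of $\rho$ in $\bar I\rtimes\langle f\rangle$.

Let $T_k(n)$ be the part of \eqref{geom} coming from the $\rho$ which are tame on the neck. Choose $\eps$ as in Proposition \ref{dichotomy}. If $\rho$ is not tame on the neck and all $x_i$ are $\eps$-central, then its monodromy group has a non-trivial normal $p$-subgroup. This subgroup lies in $\bar I$, since unramified extensions of $F_k$ split on discs. So $\rho$ contributes zero, by Lemma \ref{cancel}. The terms of \eqref{geom} lie in $|G|^{-1}\overline\ZZ_p$. They and the tameness condition are invariant under the automorphisms of $C/C_0$ which permute the $x_i$. Proposition \ref{divisible} therefore gives
\begin{equation}\label{tame_part}
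\lim_{n\to\infty}\big(S_k(n)-T_k(n)\big)=0.
\end{equation}

\emph{Step 3: $T_k(n)$ does not depend on $k$.} The fields $F_k$ have the same $\breve F$. So their curves all contain the same cylinder $3/4\le v(\pi)\le4/3$, and they differ only in the length of the neck. A torsor which is tame on the neck amounts to two pieces of data. The first is a torsor on the cylinder which is tame Kummer on its two overlaps with the neck. The second is an isomorphism between one of these Kummer torsors and the Frobenius twist of the other. By our congruence on $k$, these data do not depend on $k$. We obtain a bijection between the terms of $T_k(n)$ and $T_{k'}(n)$. It preserves automorphism groups, local monodromies and invariant chains.

It remains to check that it preserves $c(\rho)$. Suppose that $\rho$ has a lift with central monodromy $z$. On the neck this lift differs from the tame Kummer lift by a $\mu_r$-torsor. The ring of functions on the neck is a principal ideal domain \cite[Th\'eor\`eme 2.5.1]{FF}, so this torsor is given by the $r$-th root of a unit.

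We may take this unit to be a meromorphic function on the curve, because such functions are dense. Indeed, let $g\in W_{\OO_{F_k}}(\OO_C)[1/\pi[\varpi]]$, let $\varphi$ be the Frobenius of $F_k$, and let $b\in C$ have valuation $q^k/(q^k-1)$. As $i\to\infty$, the quotients
$$\sum_{j\in\ZZ}\pi^{-ij}\varphi^j(g[b]^i)\Big/\sum_{j\in\ZZ}\pi^{-ij}\varphi^j([b]^i)$$
converge to $g$ on the neck, since the term $j=0$ dominates for $1<v(\pi)<q^k$.

Twist the lift by the $r$-th root of this function. It becomes tame on the neck, and it acquires central monodromy along a divisor of degree zero outside the neck. We can now transport it to the curve of $F_{k'}$. There the same divisor is principal by (F1), so we can twist the extra monodromy away. This gives a lift with the same $z$. The argument is symmetric in $k$ and $k'$, so $c(\rho)$ is preserved.

By \eqref{tame_part} the limit \eqref{limit} takes the same value for infinitely many $k$. Hence $m_d=0$ for all $d>d_0$.
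\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_A}]
If $p^d>|Q|$, apply Theorem \ref{intro_B} with $\tau=1$. Otherwise $\cC(B,d,\lambda)$ is empty. Indeed, as $Q$ is central, every $\psi\in\Irr(G_\sigma)$ satisfies $p^{d(\psi)}\ge|Q|$. If equality holds, then $\psi$ has defect zero for a twisted group algebra of $G_\sigma/Q$. So it reduces to a projective simple module of $G_\sigma/Q$, and its block has defect group $Q$. This forces $O_p(G_\sigma)=Q$, so that $|\sigma|=0$ and the block is $B$, contrary to our assumption.
\end{proof}

The last deduction follows the known passage from the projective conjecture to the Alperin--McKay conjecture, see \cite{Dade2} and \cite[Chapter 9]{NavBook}.

\begin{proof}[Proof of Theorem \ref{intro_C}]
The Brauer correspondence commutes with $\tau$, so we may assume that $\tau$ stabilises $B$ and $b$. We argue by induction on $|G|$. Put $Q=O_p(G)$, $G'=N_G(D)$ and $p^d=|D|$. If $D=Q$ there is nothing to prove, so assume that $p^d>|Q|$.

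A block of $G_\sigma$ which induces to $B$ has a defect group contained in a conjugate of $D$. So its characters of defect $d$, if there are any, have height zero. Such characters lie over linear characters of $Q$, because heights do not increase on passing to constituents over a normal subgroup \cite[Lemma 2.2]{Murai}. Apply Theorem \ref{intro_B} to each $\tau$-stable orbit of linear characters $\lambda$, after composing $\tau$ with an inner automorphism so that it fixes $\lambda$. Summing over these orbits gives
\begin{equation}\label{am}
\sum_{(\sigma,B')}(-1)^{|\sigma|}k_0^\tau(B')=0.
\end{equation}
Here the sum is over the $G$-orbits of pairs in which $B'$ is a block of $G_\sigma$ of defect $d$ inducing to $B$, and $k^\tau_0$ counts the $\tau$-fixed characters of height zero. The same identity holds for $G'$ and $b$, with the same $Q$.

In each orbit we may choose a pair for which $B'$ has defect group $D$. This pair is unique up to $G'$-conjugacy. Its chain lies in $D$, since the last term is a normal $p$-subgroup of $G_\sigma$. By Brauer's first main theorem and the transitivity of block induction, passing to the Brauer correspondent of $B'$ in $G'_\sigma$ is a bijection between the index sets of \eqref{am} for $G$ and for $G'$. If $|\sigma|>0$ then $G_\sigma\ne G$, so corresponding terms agree by induction. Hence the terms with $|\sigma|=0$ agree as well, that is, $k_0^\tau(B)=k_0^\tau(b)$.
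\end{proof}

\end{document}
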